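\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Gm{{\mathbb G}_{\mathrm m}}
\newcommand\Qcm{{\Q^{\mathrm{cm}}}}
\newcommand\Qab{{\Q^{\mathrm{ab}}}}
\newcommand\ns{{\mathrm{ns}}}
\newcommand\tors{{\mathrm{tors}}}
\newcommand\height{{\mathrm h}}
\newcommand\BB{{\mathcal B}}
\newcommand\DD{{\mathcal D}}
\newcommand\MM{{\mathcal M}}
\newcommand\OO{{\mathcal O}}
\newcommand\PP{{\mathcal P}}
\newcommand\bfa{{\mathbf a}}
\newcommand\bfP{{\mathbf P}}
\newcommand\bfR{{\mathbf R}}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\im{Im}

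\title{Integral points on modular curves over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the non-real integral points of modular curves over CM fields of arbitrary degree. For every prime $p\ge17$, the curve $X_\ns^+(p)$ has only finitely many such points over all CM fields together, and they satisfy $\log|j|\le Cp$ with an absolute constant~$C$. For large~$N$, the curve $X_1(N)$ has none. More generally, for elliptic curves with non-real integral $j$-invariant we prove Merel's theorem with the degree over~$\Q$ replaced by the degree over any CM field. In particular, the torsion of such curves over~$\Qab$ is bounded by an absolute constant.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Mazur~\cite{Ma78} proved that for large~$p$ the only rational points of $X_0(p)$ are the cusps. Bilu, Parent and Rebolledo~\cite{BP11,BPR13} obtained the analogous result, with CM points allowed, for the normalizer of a split Cartan subgroup. This reduced Serre's uniformity problem over~$\Q$ to the curve $X_\ns^+(p)$ attached to the normalizer of a non-split Cartan subgroup.

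A point~$P$ of a modular curve is called \textsl{integral} if $j(P)$ is an algebraic integer. Bajolet and Sha~\cite{BS14} used Baker's method to bound the integral points of $X_\ns^+(p)$ over~$\Q$. For general~$p$ their bound for $\log|j|$ is of size $p^{(2+o(1))p}$. Bajolet, Bilu and Matschke~\cite{BBM21} turned this into an algorithm, found only CM points for $11\le p\le97$, and conjectured that the same holds for all $p\ge11$. (See Furio \cite[Section~2.3]{Fu24} for a difficulty with their reduction step. We use from~\cite{BBM21} only the theory of modular units.)

Over number fields, the model for a uniform result is Merel's theorem~\cite{Me96}: the torsion of an elliptic curve is bounded in terms of the degree~$d$ of the field. For integral~$j$, Hindry and Silverman~\cite{HS99} proved the bound $O(d\log d)$. Very recently, proofs of Vojta's conjecture have been announced, together with a bound of the form $Cd^4$ in Serre's problem. See Turcas \cite[Section~1.4]{Tu26}, who also deduces uniformity in each degree from the Bombieri--Lang conjecture.

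All these bounds depend on the degree, so they give nothing over a field such as~$\Qab$. There, Ribet~\cite{Ri81} proved that each elliptic curve has finite torsion, and Chou~\cite{Ch19} obtained a uniform bound for curves defined over~$\Q$. We know of no uniform bound when the curve itself varies over~$\Qab$.

In this article we prove results that do not depend on the degree. Let~$\Qcm$ be the union of all CM fields; it contains~$\Qab$. An element of~$\Qcm$ is either totally real or has no real conjugate. In the second case we call it \textsl{non-real}.

\begin{theorem}
\label{tns}
For a prime $p\ge17$, let $\PP_p$ be the set of points $P\in X_\ns^+(p)(\Qcm)$ such that $j(P)$ is a non-real algebraic integer.
\begin{enumerate}
\item The set $\PP_p$ is finite.
\item There is an absolute constant~$C$ such that $\log|j(P)|\le Cp$ for all $P\in\PP_p$.
\end{enumerate}
\end{theorem}

The set $\PP_p$ is Galois stable, so the bound holds for all conjugates of $j(P)$, and hence for its height.

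For the curves $X_1(N)$ we obtain complete uniformity. We can also allow poles of~$j$, and extensions of CM fields. For a CM field~$k$ we denote by~$k^+$ its maximal totally real subfield.

\begin{theorem}
\label{ttors}
For every $n\ge1$ there is a constant $C(n)$ with the following property. Let~$k$ be a CM field, $K/k$ an extension of degree at most~$n$, and $E/K$ an elliptic curve whose invariant~$j$ satisfies $k\subset k^+(j)$. Let~$s$ be the number of primes~$\mathfrak p$ of~$k$ such that $\bar{\mathfrak p}\ne\mathfrak p$ and~$j$ has a pole above~$\mathfrak p$. Then
$$
\#E(K)_\tors\le C(n)^{s+1}.
$$
\end{theorem}

The condition $k\subset k^+(j)$ says that the minimal polynomial of~$j$ over~$k$ has a non-real coefficient. Applying the theorem with $K=k$ to all sufficiently large CM fields, we obtain the following.

\begin{corollary}
\label{cab}
There is an absolute constant~$C$ such that $\#E(\Qcm)_\tors\le C$ for every elliptic curve $E/\Qcm$ whose $j$-invariant is a non-real algebraic integer. In particular, for $N>C$ all integral points of $X_1(N)$ over~$\Qab$ have totally real $j$-invariant.
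\end{corollary}

Neither hypothesis on~$j$ can be removed from Theorem~\ref{tns} or from the bound in Corollary~\ref{cab}. The cusps of $X_\ns^+(p)$ and of $X_1(p)$ are all real, so by Rumely's Fekete--Szeg\H{o} theorem~\cite{Ru13} these curves have infinitely many totally real integral points. They also have infinitely many points over~$\Qcm$ with non-real~$j$, by Moret-Bailly's theorem~\cite{MB89} applied to the Weil restriction from $\Q(i)$. We shall not use these two facts.

Let us also say what we do not prove. Rational points are real, so our results do not settle the conjecture of~\cite{BBM21}. Nor do we show that $\PP_p$ is empty for large~$p$. The isogeny estimates bound the height of a non-CM point of given degree from below by a multiple of~$p$, so Theorem~\ref{tns} just fails to contradict them.

Our starting point is Kronecker's theorem: if~$\eta$ is a unit of a CM field, then $\eta/\bar\eta$ is a root of unity. This fact has long been applied to unit equations, notably by Gy\H{o}ry; see~\cite{EG15}. We apply it to the modular units of Kubert and Lang~\cite{KL81}. Instead of a linear form in the logarithms of fundamental units, we obtain a torsion point on a subvariety of a torus, and the field disappears from the problem.

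Two further ideas give the uniformity in the level. On $X_\ns^+(p)$, Weil's bound supplies units whose expansions at a given cusp have gaps of length comparable to $\log p$. Their arguments then have very different sizes, which rules out a short multiplicative relation. On $X_1(N)$, the multiples of a torsion point give many points on a variety of bounded degree. We combine the uniform Mordell--Lang plus Bogomolov theorem for tori with a zero estimate on the Weil restriction of~$E$.

\subsection{Plan of the article}

Section~\ref{stori} collects the results on tori that we need. Section~\ref{sunits} describes the modular units on $X_\ns^+(p)$. The two parts of Theorem~\ref{tns} are proved in Sections~\ref{sfin} and~\ref{sbound}. Sections~\ref{szero} and~\ref{sheights} contain a zero estimate and a height estimate, from which Theorem~\ref{ttors} is deduced in Section~\ref{stors}. Sections~\ref{szero}--\ref{stors} do not depend on Sections~\ref{sunits}--\ref{sbound}.

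\subsection{Notation and conventions}

\paragraph{Fields.}
Number fields are subfields of~$\C$. A CM field is a totally imaginary quadratic extension of a totally real number field. A compositum of CM fields is CM. Complex conjugation commutes with every embedding of a CM field~$k$, so for $x\in k^\times$ all conjugates of $x/\bar x$ have modulus~$1$.

\paragraph{Heights.}
The absolute values $|\cdot|_v$ of a number field~$k$ extend the usual ones on~$\Q$, and $d_v=[k_v:\Q_v]/[k:\Q]$. The absolute logarithmic height of $x\in k^\times$ is
\begin{equation}
\label{eheight}
\height(x)=\frac12\sum_vd_v\bigl|\log|x|_v\bigr|.
\end{equation}

\paragraph{Tori.}
For $z\in\Gm^r$ and $\lambda\in\Z^r$ we write $z^\lambda=\prod z_i^{\lambda_i}$ and $|\lambda|=\max|\lambda_i|$. A \textsl{coset} is a translate of a subtorus, and a \textsl{torsion coset} is a translate of a subtorus by a torsion point. A \textsl{hypersurface of size~$D$} is the zero set in $\Gm^r$ of a non-zero polynomial with algebraic coefficients and of degree at most~$D$ in each variable.

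\section{Subvarieties of tori}
\label{stori}

We use three known theorems. The first is due to Laurent~\cite{La84}.

\begin{theorem}
\label{tlaurent}
An irreducible subvariety of $\Gm^r$ in which the torsion points are Zariski dense is a torsion coset.
\end{theorem}

For the second, see Aliev and Smyth~\cite{AS12}. Sharper bounds are given by Mart\'inez~\cite{Mar15}.

\begin{theorem}
\label{tcount}
There is an absolute constant~$c_1$ such that a hypersurface of size $D\ge2$ in $\Gm^3$ contains at most $D^{c_1}$ maximal torsion cosets.
\end{theorem}

The third is the uniform Mordell--Lang plus Bogomolov theorem for tori. See R\'emond~\cite{Re02}, and Evertse, Schlickewei and Schmidt~\cite{ESS02} for the linear case, to which it can be reduced.

\begin{theorem}
\label{tremond}
Given~$r$ and~$D$, there exist $\varepsilon>0$ and~$c_2$ with the following property. Let $V\subset\Gm^r$ be a hypersurface of size~$D$, and let~$\Lambda$ be a subgroup of $\Gm^r(\bar\Q)$ of finite rank~$\varrho$. Consider the points of~$V$ of the form $\gamma z$, where $\gamma\in\Lambda$ and $\height(z_i)\le\varepsilon$ for all~$i$. They lie in the union of at most $c_2^{\varrho+1}$ cosets contained in~$V$.
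\end{theorem}

We pass from cosets to monomials as follows.

\begin{lemma}
\label{lmono}
If a coset lies in a hypersurface of size~$D$, then some $z^\lambda$ with $0<|\lambda|\le D$ is constant on it.
\end{lemma}

\begin{proof}
On the coset, each monomial of the defining polynomial is a constant multiple of a character of the subtorus. Distinct characters are linearly independent, so two of the monomials give the same character. Take their quotient.
\end{proof}

\begin{corollary}
\label{crel}
There is an absolute constant~$c_3$ with the following property. If a torsion point $z\in\Gm^3$ lies on a hypersurface of size $D\ge2$ defined over~$\Q$, then $z^\mu=1$ for some~$\mu$ with $0<|\mu|\le D^{c_3}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lmono} to a maximal torsion coset through~$z$. The Galois group permutes the maximal torsion cosets, so the root of unity~$z^\lambda$ has at most $D^{c_1}$ conjugates. Its order~$m$ satisfies $m\le2\varphi(m)^2\le2D^{2c_1}$. Take $\mu=m\lambda$.
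\end{proof}

\section{Modular units on $X_\ns^+(p)$}
\label{sunits}

In Sections~\ref{sunits}--\ref{sbound} we fix a prime $p\ge17$ and put $\zeta=e^{2\pi i/p}$ and $X=X_\ns^+(p)$. The curve~$X$ is defined over~$\Q$. It has $\nu=(p-1)/2$ cusps, all of width~$p$. We denote by~$Y$ their complement.

\subsection{The units}

We recall some facts from \cite[Chapter~2]{KL81} and \cite[Sections~4--6]{BBM21}. For a non-zero $\bfa=(a_1,a_2)\in\F_p^2$, let~$u_\bfa$ be the $12p$-th power of the corresponding Siegel function. It is a modular unit on $X(p)$, and $\mathrm{GL}_2(\F_p)$ acts by $u_\bfa^\sigma=u_{\bfa\sigma}$. If $0\le a_1<p$ and $t=e^{2\pi i\tau/p}$, then
\begin{equation}
\label{esiegel}
u_\bfa(\tau)=t^{6a_1^2-6a_1p+p^2}\,\zeta^{6a_1a_2}
\prod_{\substack{m\ge0\\m\equiv a_1}}(1-t^m\zeta^{a_2})^{12p}
\prod_{\substack{m>0\\m\equiv-a_1}}(1-t^m\zeta^{-a_2})^{12p},
\end{equation}
where the congruences are modulo~$p$.

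Fix a non-square $\Xi\in\F_p$. We realize the normalizer of a non-split Cartan subgroup as the group of matrices $\sigma$ which multiply the form $a_2^2-\Xi a_1^2$ by a scalar. This scalar is $\pm\det\sigma$. For~$b$ in $\BB=\F_p^\times/\{\pm1\}$ put
$$
\OO_b=\{\bfa:a_2^2-\Xi a_1^2=\pm b\},\qquad U_b=\prod_{\bfa\in\OO_b}u_\bfa.
$$
The set~$\OO_b$ has $2(p+1)$ elements. The function~$U_b$ is a modular unit on~$X$, defined over the real field $\Q(\zeta+\bar\zeta)$. A product $\prod U_b^{m_b}$ is constant if and only if all the~$m_b$ are equal \cite[Section~6.3]{BBM21}.

Let~$\MM$ be the group generated by the quotients $U_{bx^2}/U_b$, with $b\in\BB$ and $x\in\F_p^\times$. We identify an element of~$\MM$ with its vector of exponents $(m_b)$, which satisfies $\sum m_b=0$. The squares have index at most~$2$ in~$\BB$. Hence~$\MM$ is free of rank at least $\nu-2$, and the divisor map is injective on it.

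\begin{proposition}
\label{pkron}
If $P\in X(\Qcm)$ is an integral point and $u\in\MM$, then
$$
u(P)/u(\bar P)=u(P)/\overline{u(P)}
$$
is a root of unity.
\end{proposition}

\begin{proof}
The two quotients are equal because~$u$ is defined over a real field. By~\eqref{esiegel}, the leading coefficient of $u_{x\bfa}/u_\bfa$ is a root of unity or a cyclotomic unit. So all coefficients of its expansion are algebraic integers. Its conjugates over $\Q(j)$ and its inverse are functions of the same form, and none has a pole on the upper half-plane. Therefore $u_{x\bfa}/u_\bfa$ and its inverse are integral over $\Z[j]$. Since $\OO_{bx^2}=x\OO_b$, the same holds for~$u$. Thus $u(P)$ is a unit of a CM field, and Kronecker's theorem applies.
\end{proof}

\subsection{The expansion at a cusp}
\label{ssexp}

Let $\sigma\in\mathrm{SL}_2(\Z)$. Then $U_b(\sigma\tau)$ is the product of the $u_\bfa(\tau)$ over $\OO_b\sigma$, and this set is defined by an anisotropic quadratic form. Multiplying~$\sigma$ on the right by a suitable matrix $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ completes the square. The form then becomes a constant multiple of $a_2^2-\xi a_1^2$, where~$\xi$ is a non-square. This changes neither the cusp $\sigma(i\infty)$ nor the imaginary part of the~$\tau$ which represents a given point. We absorb the constant into~$b$; this relabelling does not change~$\MM$.

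For $m\ge1$ put
$$
Y_b(m)=\{y\in\F_p:y^2-\xi m^2=\pm b\}.
$$
This set has at most four elements and is stable under $y\mapsto-y$. Since the form is even in each variable, \eqref{esiegel} gives
\begin{equation}
\label{eexp}
U_b(\sigma\tau)=\ell_b\,t^{\gamma_b}\prod_{m\ge1}\ \prod_{y\in Y_b(m)}(1-t^m\zeta^y)^{24p},
\end{equation}
where~$\ell_b$ is real and non-zero, and~$\gamma_b$ is an integer with
\begin{equation}
\label{egamma}
|\gamma_b|\le2(p+1)p^2\le3p^3.
\end{equation}
The function~$t$ is a local parameter at the cusp, so~$\gamma_b$ is the order of~$U_b$ there.

\begin{lemma}
\label{lparam}
Let~$c$ be a cusp and $\MM_1\subset\MM$ a subgroup of rank at least $\nu-3$. There is $u\in\MM_1$ such that $\ord_cu=0$ and $u-u(c)$ has a simple zero at~$c$.
\end{lemma}

\begin{proof}
Use the expansion~\eqref{eexp} at~$c$, and define a linear map $\psi:\Q^\BB\to\Q(\zeta)$ by
$$
\psi\bigl((m_b)\bigr)=\sum_bm_b\sum_{y\in Y_b(1)}\zeta^y.
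$$
If $\ord_cu=0$, then $u=u(c)\bigl(1-24p\,\psi(u)t+\cdots\bigr)$.

The sets $Y_b(1)$ partition~$\F_p$. Since $p\ge17$, at least five of them are non-empty. The only rational relation between the~$\zeta^y$ is that their sum vanishes. Hence~$\psi$ has rank at least~$4$, and its kernel has dimension at most $\nu-4$. The kernel contains $(1,\ldots,1)$, so it meets the hyperplane $\sum m_b=0$ in dimension at most $\nu-5$. The elements of~$\MM_1$ of order~$0$ at~$c$ form a group of rank at least $\nu-4$. So one of them has $\psi(u)\ne0$.
\end{proof}

\section{Finiteness}
\label{sfin}

We prove the first part of Theorem~\ref{tns}. Suppose that~$\PP_p$ is infinite. The Zariski closure of the set of pairs $(P,\bar P)$, with $P\in\PP_p$, then has an irreducible component $S\subset Y\times Y$ of positive dimension. Such pairs are dense in~$S$.

Let $\pi_1,\pi_2$ be the two projections. As~$u$ runs through a basis of~$\MM$, the functions $(u\circ\pi_1)/(u\circ\pi_2)$ map~$S$ to a torus. By Proposition~\ref{pkron} and Theorem~\ref{tlaurent}, the closure of the image is a coset, of dimension at most $\dim S$. Therefore the group
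$$
\MM_1=\{u\in\MM:\text{$(u\circ\pi_1)/(u\circ\pi_2)$ is constant on~$S$}\}
$$
has rank at least $\nu-2-\dim S>0$. If $S=Y\times Y$, then~$\MM_1$ is trivial. So~$S$ is a curve, and~$\MM_1$ has rank at least $\nu-3$.

Let~$\tilde S$ be the smooth projective model of~$S$, and extend the projections to maps $\tilde S\to X$. We may assume that~$\pi_1$ is not constant. We claim that there are a cusp~$c$ and a point $x\in\tilde S$ with
\begin{equation}
\label{ecorner}
\pi_1(x)=\pi_2(x)=c.
\end{equation}
If not, choose for every cusp~$c$ a point~$x$ with $\pi_1(x)=c$. Then $\pi_2(x)\ne c$. The equality
$$
\ord_x(u\circ\pi_1)=\ord_x(u\circ\pi_2)\qquad(u\in\MM_1)
$$
is a linear relation satisfied by the divisors of~$\MM_1$. It involves~$c$ and at most one other cusp. Every cusp occurs in one of these relations, so they span a space of dimension at least $\nu/2\ge4$. This is impossible, because the divisors of~$\MM_1$ span a space of codimension at most~$3$. The claim is proved.

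Let~$x$ and~$c$ satisfy~\eqref{ecorner}, and take~$u$ as in Lemma~\ref{lparam}. Evaluating at~$x$ shows that the constant $(u\circ\pi_1)/(u\circ\pi_2)$ is~$1$. Since~$u$ is injective near~$c$, we have $\pi_1=\pi_2$ near~$x$, and hence everywhere. Thus~$S$ is the diagonal. But $P\ne\bar P$ for $P\in\PP_p$, a contradiction. \qed

\section{The bound for $j$}
\label{sbound}

We prove the second part of Theorem~\ref{tns}. By the first part, we may assume that~$p$ exceeds any given absolute constant. Put
$$
R=\Bigl\lfloor\frac{\log p}{10}\Bigr\rfloor,\qquad R_0=\Bigl\lfloor\frac R{10}\Bigr\rfloor\ge\frac{\log p}{200}.
$$

Let $P\in\PP_p$. Represent it as $\sigma\tau$, where~$\sigma$ is normalized as in Section~\ref{ssexp} and~$\tau$ lies in an integer translate of the standard fundamental domain. Write $t=\rho e^{i\phi}$. Since $j(P)$ is not real, neither is~$t$, so that
$$
\delta=|\sin\phi|>0.
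$$
We have $|j(P)|\le\rho^{-p}+2079$ by \cite[Section~2.3]{BBM21}. It therefore suffices to obtain a contradiction from the assumption
\begin{equation}
\label{eassume}
\rho\le1/4,\qquad\eta:=\rho^{R_0}\le p^{-c_4},
\end{equation}
where $c_4\ge3$ is an absolute constant, chosen below. Indeed, if~\eqref{eassume} fails, then $\log\rho^{-1}\le200c_4$.

\subsection{Units with long gaps}

\begin{lemma}
\label{lgaps}
There is a square $b\in\F_p^\times$ such that $Y_b(m)$ is empty for $1\le m\le R$. For every~$m_0$ with $1\le m_0\le R$ there is a square~$b$ such that $Y_b(m_0)=\{y,-y\}$ with $y\ne0$, and $Y_b(m)$ is empty for all other $m\le R$.
\end{lemma}

\begin{proof}
In both cases it is enough to prescribe the Legendre symbols of the $k=2R+1$ linear polynomials~$b$ and $\xi m^2\pm b$, with $1\le m\le R$. They have distinct roots, because $2R^2<p$. By Weil's bound for character sums, each choice of signs is realized by at least $2^{-k}p-k\sqrt p-k$ values of~$b$. This is positive for large~$p$, since $2^k\le2p^{1/7}$.
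\end{proof}

By~\eqref{eexp},
\begin{equation}
\label{earg}
U_b(P)/\overline{U_b(P)}=\exp\bigl(2i(\gamma_b\phi+24pF_b)\bigr),
\end{equation}
where
\begin{equation}
\label{eF}
F_b=\im\sum_{m\ge1}\sum_{y\in Y_b(m)}\log(1-t^m\zeta^y)
=-\sum_{m,k\ge1}\frac{\rho^{mk}\sin(mk\phi)}k\sum_{y\in Y_b(m)}\zeta^{ky}.
\end{equation}
The last sum over~$y$ is real and at most~$4$ in absolute value.

For all $m\ge1$ we have
$$
|\sin m\phi|\le m\delta,\qquad\delta\le|\sin m\phi|+|\sin(m+1)\phi|.
$$
So for $l=1,2,3,4$ we can choose $m_l\in\{2lR_0,\,2lR_0+1\}$ with $|\sin m_l\phi|\ge\delta/2$. Let~$b_0$ be given by the first assertion of Lemma~\ref{lgaps}, and~$b_l$ by the second with $m_0=m_l$. Put
$$
V_l=U_{b_l}/U_{b_0}\in\MM,\qquad A_l=\gamma_{b_l}-\gamma_{b_0},\qquad G_l=F_{b_l}-F_{b_0}.
$$

\begin{lemma}
\label{lscales}
The numbers $G_1,\ldots,G_4$ are non-zero, and
$$
|G_1|\le p\eta,\qquad|G_{l+1}|\le2p^2\eta\,|G_l|\quad(l=1,2,3).
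$$
\end{lemma}

\begin{proof}
The term of $F_{b_l}$ with $m=m_l$ and $k=1$ is $-2\rho^{m_l}\sin(m_l\phi)\cos(2\pi y/p)$. Since $|\cos(2\pi y/p)|\ge1/p$, its absolute value lies between $\delta\rho^{m_l}/p$ and $2R\delta\rho^{m_l}$.

The terms with $m=m_l$ and $k\ge2$ contribute at most $4R\delta\rho^{2m_l}$. In each of $F_{b_l}$ and $F_{b_0}$, the terms with $m>R$ contribute at most
$$
4\delta\sum_{m>R}\sum_{k\ge1}m\rho^{mk}\le16(R+1)\delta\rho^{R+1}.
$$
There are no other terms. Both $m_l$ and $R+1-m_l$ are at least~$R_0$. So the total error is at most $36(R+1)\eta\,\delta\rho^{m_l}$, which is less than $\delta\rho^{m_l}/(2p)$ by~\eqref{eassume}. Hence
$$
\frac{\delta\rho^{m_l}}{2p}\le|G_l|\le p\,\delta\rho^{m_l}.
$$
The lemma follows, because $m_1\ge R_0$ and $m_{l+1}-m_l\ge R_0$.
\end{proof}

\subsection{A short relation}

By Proposition~\ref{pkron}, the numbers $z_l=V_l(P)/V_l(\bar P)$ are roots of unity. We have no bound for their orders, since the degree of~$P$ is arbitrary. The next lemma is a substitute.

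\begin{lemma}
\label{lshort}
There is $\lambda\in\Z^4$ such that
$$
0<|\lambda|\le p^{c_5},\qquad\sum\lambda_lA_l=0,\qquad z^\lambda=1,
$$
where~$c_5$ is an absolute constant, independent of~$c_4$.
\end{lemma}

\begin{proof}
By~\eqref{egamma}, the order of~$V_l$ at any cusp is at most $6p^3$ in absolute value. In particular $|A_l|\le6p^3$. So there are three independent vectors $\alpha_1,\alpha_2,\alpha_3\in\Z^4$ orthogonal to $(A_l)$, each with at most two non-zero entries and with $|\alpha_i|\le6p^3$. The unit $w_i=\prod_lV_l^{\alpha_{il}}$ has order at most $e=72p^6$, in absolute value, at every cusp.

Put $W_i=(w_i\circ\pi_1)/(w_i\circ\pi_2)$ and $D=9e^2p^3$. Let~$\mathcal L$ be the space of functions on~$X$ defined over $\Q(\zeta)$, regular on~$Y$, and with poles of order at most $3De$. Its dimension is at most $3Dep$. The $(D+1)^3$ monomials $W^\mu$ with $0\le\mu_i\le D$ lie in $\mathcal L\otimes_{\Q(\zeta)}\mathcal L$. The dimension of this space over~$\Q$ is at most $p(3Dep)^2=D^3$. So the monomials are linearly dependent over~$\Q$.

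It follows that the torsion point $(z^{\alpha_1},z^{\alpha_2},z^{\alpha_3})$ lies on a hypersurface of size~$D$ defined over~$\Q$. Take~$\mu$ from Corollary~\ref{crel}, and put $\lambda=\sum\mu_i\alpha_i$.
\end{proof}

\subsection{Conclusion}

Take $c_4=c_5+5$. Lemma~\ref{lshort} and~\eqref{earg} show that $24p\sum\lambda_lG_l\in\pi\Z$. By Lemma~\ref{lscales}, the absolute value of this number is at most $96p^{c_5+2}\eta<\pi$. Hence $\sum\lambda_lG_l=0$. If~$l$ is the first index with $\lambda_l\ne0$, then
$$
|G_l|\le\sum_{l'>l}|\lambda_{l'}G_{l'}|\le6p^{c_5+2}\eta\,|G_l|<|G_l|.
$$
This contradiction refutes~\eqref{eassume} and completes the proof of Theorem~\ref{tns}. \qed

\section{A zero estimate}
\label{szero}

The following lemma is a simple case of the zero estimates of Masser--W\"ustholz and Philippon~\cite{Ph86}. We include the proof, which follows their argument.

\begin{lemma}
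\label{lzero}
Let~$B$ be an abelian variety of dimension $g\ge1$ over~$\bar\Q$, embedded in a projective space, and let $\Gamma\subset B$ be a finite subgroup. Suppose that a form of degree~$D$ vanishes on~$\Gamma$ but not identically on~$B$. Then there is an abelian subvariety $B_1\ne B$ such that
$$
[\Gamma:\Gamma\cap B_1]\deg B_1\le D^g\deg B.
$$
\end{lemma}

\begin{proof}
Let~$V$ be the divisor of the form on~$B$. We first show that if~$Z$ is any intersection of translates of~$V$, then the degrees of its irreducible components add up to at most $D^g\deg B$. Start from~$B$. Whenever an irreducible variety is not contained in~$Z$, intersect it with one of the given translates which does not contain it, and keep the components. The translates are numerically equivalent to~$V$, so one round of this multiplies the total degree by at most~$D$. After~$g$ rounds we discard the points outside~$Z$. The remaining varieties have union~$Z$, which gives the bound.

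Now put $W=\bigcap_{\gamma\in\Gamma}(V-\gamma)$. This proper closed subset contains~$0$ and is stable under~$\Gamma$. Let~$W_0$ be a component of maximal dimension, and put
$$
Z=\{x\in B:x+W_0\subset W\}=\bigcap_{\gamma\in\Gamma,\ w\in W_0}(V-\gamma-w).
$$
For $x\in Z$, the variety $x+W_0$ is a component of~$W$. So~$Z$ is a finite union of translates of~$B_1$, the identity component of the stabilizer of~$W_0$. Since $\Gamma\subset Z$, there are at least $[\Gamma:\Gamma\cap B_1]$ of them.
\end{proof}

\section{Elliptic functions at torsion points}
\label{sheights}

From now on $k$, $K$, $E$ and~$s$ are as in Theorem~\ref{ttors}. We may assume that $[K:k]=n$. Fix a Weierstrass equation of~$E$ over~$K$, with discriminant~$\Delta$. For a non-zero point $Q\in E(K)$ put
$$
f_Q=\bigl(x-x(Q)\bigr)^6/\Delta.
$$
This function does not depend on the equation. Its divisor is $6\bigl([Q]+[-Q]-2[0]\bigr)$. For $R\in E(K)$ distinct from~$0$ and~$\pm Q$, put
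\begin{equation}
\label{ez}
z(Q,R)=\mathrm N_{K/k}f_Q(R)\big/\,\overline{\mathrm N_{K/k}f_Q(R)}.
\end{equation}
For $M\ge2$ put $\epsilon(M)=\sup_{m\ge M}(\log m)/\varphi(m)$. This tends to~$0$ as $M\to\infty$.

\begin{proposition}
\label{psmall}
There is a subgroup $\Lambda\subset\bar\Q^\times$ of rank at most~$s$ with the following property. Let $Q,R\in E(K)$ be torsion points such that $Q$, $R$, $R+Q$ and $R-Q$ all have order at least~$M$. Then there is $\gamma\in\Lambda$ with
$$
\height\bigl(z(Q,R)/\gamma\bigr)\le36n\,\epsilon(M).
$$
\end{proposition}

\begin{proof}
Let~$v$ be a place of~$K$, above a rational prime~$\ell$, at which~$j$ is integral. Over a finite extension of~$K_v$, take an equation with good reduction and put $\lambda_v(T)=\frac12\log\max\{1,|x(T)|_v\}$. The quasi-parallelogram law \cite[Chapter~VI]{Si94} reads
$$
-\log|f_Q(R)|_v=6\bigl(\lambda_v(R+Q)+\lambda_v(R-Q)-2\lambda_v(R)-2\lambda_v(Q)\bigr).
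$$
Let~$T$ be a torsion point of order $m>1$. By \cite[Theorem~VII.3.4]{Si86} we have $0\le\lambda_v(T)\le\theta_\ell(T)$, where $\theta_\ell(T)=(\log\ell)/\varphi(m)$ if~$m$ is a power of~$\ell$, and $\theta_\ell(T)=0$ otherwise. Therefore $\bigl|\log|f_Q(R)|_v\bigr|\le\Theta_\ell$, where
$$
\Theta_\ell=6\bigl(\theta_\ell(R+Q)+\theta_\ell(R-Q)+2\theta_\ell(R)+2\theta_\ell(Q)\bigr),\qquad\sum_\ell\Theta_\ell\le36\,\epsilon(M).
$$

Let~$S$ be the set of the~$s$ primes in Theorem~\ref{ttors}. Choose $S_0\subset S$ containing exactly one prime from each conjugate pair that meets~$S$. Let~$h$ be the class number of~$k$, and for $\mathfrak p\in S_0$ let $\pi_{\mathfrak p}$ generate $\mathfrak p^h$. Let~$\Lambda$ consist of the algebraic numbers having a positive power in the group generated by the $\pi_{\mathfrak p}/\bar\pi_{\mathfrak p}$.

Write $z=z(Q,R)$, and choose $\gamma\in\Lambda$ with
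$$
\gamma^h=\prod_{\mathfrak p\in S_0}(\pi_{\mathfrak p}/\bar\pi_{\mathfrak p})^{\ord_{\mathfrak p}z}.
$$
Since $z\bar z=1$, the element $(z/\gamma)^h$ of~$k$ has absolute value~$1$ at the infinite places, at the primes fixed by conjugation, and at the primes of $S\cup\bar S$. Let $\mathfrak p\mid\ell$ be any other prime. There its absolute value is $|z|_{\mathfrak p}^h$. Moreover~$j$ is integral above both~$\mathfrak p$ and~$\bar{\mathfrak p}$, so that $\bigl|\log|z|_{\mathfrak p}\bigr|\le2n\Theta_\ell$. Now~\eqref{eheight} gives $\height(z/\gamma)\le n\sum_\ell\Theta_\ell$.
\end{proof}

\section{Uniform boundedness of torsion}
\label{stors}

In this section $\kappa_1,\kappa_2,\ldots$ are positive constants that depend only on~$n$.

\subsection{The Weil restriction}

Let~$\sigma$ run through the $2n$ embeddings $K\to\bar\Q$ over~$k^+$, and let~$\sigma_0$ be the inclusion. Put $e_\sigma=1$ if~$\sigma$ is the identity on~$k$, and $e_\sigma=-1$ otherwise. The hypothesis $k\subset k^+(j)$ is used only through the implication
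\begin{equation}
\label{enonreal}
\sigma(j)=j\ \Longrightarrow\ e_\sigma=1.
\end{equation}

Put $A=\prod_\sigma E^\sigma$, with projections~$\pi_\sigma$. We embed each factor as a plane cubic and~$A$ by the Segre map. Let~$L$ be the hyperplane bundle. Then $\dim H^0(A,L^m)=(3m)^{2n}$ for $m\ge1$, and every section of~$L^m$ is the restriction of a form of degree~$m$. The degrees of~$A$ and of $\ker\pi_\sigma$ depend only on~$n$. We shall use B\'ezout's inequality in the following form: the degrees of the components of an intersection of irreducible varieties add up to at most the product of their degrees.

The absolute Galois group of~$k^+$ acts on $A(\bar\Q)$ by $(gZ)_{g\sigma}=g(Z_\sigma)$. It permutes the factors transitively and preserves the degrees of subvarieties. For $R\in E(K)$, it fixes the point $\bfR=(R^\sigma)_\sigma$.

Let $P\in E(K)$ be a torsion point. We call a pair $(B,P)$ \textsl{admissible} if~$B$ is a Galois stable abelian subvariety of~$A$ containing~$\bfP$.

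Put $r=2n+1$. If the order of~$P$ exceeds~$r$, define rational functions on~$A$ by
$$
\Phi_i=\prod_\sigma\bigl(f_{iP}^\sigma\circ\pi_\sigma\bigr)^{e_\sigma}\qquad(i=1,\ldots,r).
$$
Writing each $x-x(iP)$ as a quotient of linear forms, we get $\Phi_i=F_i/G_i$ with $F_i,G_i\in H^0(A,L^6)$. These sections do not vanish at~$\bfR$ if $R\ne0,\pm iP$, and then
\begin{equation}
\label{ePhi}
\Phi_i(\bfR)=z(iP,R).
\end{equation}

\subsection{Multiplicative independence}

\begin{lemma}
\label{lindep}
Let $(B,P)$ be admissible, with $B\ne0$, and let~$N$ be the order of~$P$. If $N>\kappa_1\deg B$, then $\Phi_1,\ldots,\Phi_r$ restrict to non-zero rational functions on~$B$ which are multiplicatively independent modulo constants.
\end{lemma}

\begin{proof}
Some projection $B\to E^\sigma$ is surjective. By Galois stability all of them are, so the restrictions are defined and non-zero. Let $H_\sigma\subset B$ be the kernels of these projections. They are Galois conjugate, so their groups of components are isomorphic. By B\'ezout's inequality, these groups have order at most $\kappa_2\deg B$.

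Let~$H$ be the identity component of $H_{\sigma_0}$, and let~$E'$ be the elliptic curve $B/H$. Let~$\Sigma$ be the set of~$\sigma$ for which $H_\sigma$ has identity component~$H$. For $\sigma\in\Sigma$, the group $C_\sigma=H_\sigma/H$ is a finite subgroup of~$E'$, and $E'/C_\sigma\cong E^\sigma$. We claim that the divisor
$$
\DD=\sum_{\sigma\in\Sigma}e_\sigma\sum_{x\in C_\sigma}[x]
$$
on~$E'$ is not zero.

All the $C_\sigma$ are isomorphic to one group $\Z/a\Z\times\Z/b\Z$, where $a\mid b$ and $b\le\kappa_2\deg B$. Each of them contains $E'[a]$. Choose $x_0\in C_{\sigma_0}$ of order~$b$. Then~$x_0$ and $E'[a]$ generate $C_{\sigma_0}$. So $x_0\in C_\sigma$ implies $C_\sigma=C_{\sigma_0}$. In that case $\sigma(j)=j$, and $e_\sigma=1$ by~\eqref{enonreal}. Thus the coefficient of~$x_0$ in~$\DD$ is positive, which proves the claim.

Let~$w$ be the image of~$\bfP$ in~$E'$. It has order~$N$, since it maps to~$P$. Denote by~$\DD_i$ the translate of~$\DD$ by $iw$. Consider the part of the divisor of $\Phi_i|_B$ that is supported on translates of~$H$. It is the pullback of
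$$
6(\DD_i+\DD_{-i}-2\DD_0).
$$
The support of~$\DD$ lies in $E'[b]$. If $N>2rb$, the non-zero divisors $\DD_i$ with $|i|\le r$ have pairwise disjoint supports. The divisors of the $\Phi_i|_B$ are then linearly independent. So we may take $\kappa_1=2r\kappa_2$.
\end{proof}

\subsection{Descent}

\begin{proposition}
\label{pdescent}
Let $(B,P)$ be admissible, with $B\ne0$. There are an integer $m\ge1$ and an admissible pair $(B',mP)$ such that
$$
\dim B'<\dim B,\qquad\max\{m,\deg B'\}\le\bigl(2^{s+1}\deg B\bigr)^{\kappa_3}.
$$
\end{proposition}

\begin{proof}
Put $D=(18r)^{2n}$. Let~$\varepsilon$ and~$c_2$ be given by Theorem~\ref{tremond} for these~$r$ and~$D$. Choose $M\ge2$ with $36n\,\epsilon(M)\le\varepsilon$. All these numbers depend only on~$n$.

Let~$N$ be the order of~$P$. If $N\le\max\{rM,\kappa_1\deg B\}$, take $m=N$ and $B'=0$. So assume that~$N$ is larger. Then Lemma~\ref{lindep} applies, and the points $P,2P,\ldots,rP$ have order at least~$M$.

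Consider the products $\prod_iF_i^{\mu_i}G_i^{D-\mu_i}$ with $0\le\mu_i\le D$. There are $(D+1)^r$ of them, and they lie in a space of dimension $(18rD)^{2n}=D^r$. So they are linearly dependent. Hence $\Phi=(\Phi_1,\ldots,\Phi_r)$ takes its values in a hypersurface of size~$D$.

Call $R\in\langle P\rangle$ \textsl{exceptional} if $R+iP$ has order less than~$M$ for some~$i$ with $|i|\le r$. There are at most $(2r+1)M^2$ exceptional points. For every other~$R$, Proposition~\ref{psmall} and~\eqref{ePhi} show that $\Phi(\bfR)$ is the product of an element of~$\Lambda^r$ and a point whose coordinates have height at most~$\varepsilon$. By Theorem~\ref{tremond} and Lemma~\ref{lmono}, each such~$\bfR$ satisfies one of at most $c_2^{rs+1}$ equations
$$
\Phi^\lambda=\text{const},\qquad0<|\lambda|\le D.
$$
After clearing denominators, each equation is given by a form of degree at most $6rD$. By Lemma~\ref{lindep}, none of these forms vanishes identically on~$B$. For each exceptional~$R$, choose also a linear form that vanishes at~$\bfR$ but not identically on~$B$. The product of all these forms has degree at most $\kappa_4^{s+1}$. It vanishes on $\langle\bfP\rangle$ but not identically on~$B$.

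Lemma~\ref{lzero} now gives an abelian subvariety $B_1\subsetneq B$ and an integer $m_1\ge1$ with
$$
m_1\bfP\in B_1,\qquad m_1\deg B_1\le\kappa_4^{2n(s+1)}\deg B.
$$

It remains to restore Galois stability. Every Galois conjugate of~$B_1$ has the same degree as~$B_1$ and contains $m_1\bfP$. Let~$B'$ be the identity component of the intersection of all the conjugates; it is Galois stable. By considering dimensions, $B'$ is also the identity component of an intersection~$I$ of at most $2n$ conjugates. B\'ezout's inequality gives
$$
[I:B']\deg B'\le(\deg B_1)^{2n}.
$$
With $m=m_1[I:B']$, the pair $(B',mP)$ is admissible and satisfies the required bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ttors}]
Let $P\in E(K)$ be a torsion point of maximal order~$N$, so that $\#E(K)_\tors\le N^2$. Start from the admissible pair $(A,P)$ and apply Proposition~\ref{pdescent} repeatedly. At each step the quantity $2^{s+1}\deg B$ is at most raised to the power $\kappa_3+1$. After at most $2n$ steps we reach $B=0$. The product of the integers~$m$ obtained along the way then annihilates~$P$. Hence
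$$
N\le\bigl(2^{s+1}\deg A\bigr)^{(\kappa_3+1)^{2n}}\le\kappa_5^{s+1},
$$
and the theorem follows.
\end{proof}

\end{document}
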